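\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Ex}[equation]{Example}
\newtheorem{Def}[equation]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rot}{rot}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Right orders and automorphisms of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $n\ge 6$ no subgroup of finite index in $\Aut(F_n)$ or
$\Out(F_n)$ is right-orderable, and that none acts faithfully on the circle
by homeomorphisms. More precisely, whenever such a subgroup acts on the line
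or the circle, a nontrivial power of each Nielsen transvection acts
trivially. Earlier results of this kind required either torsion in the group
or differentiability of the action. We deduce that the congruence subgroups
containing $\IA_n$ have no nontrivial right-orderable quotients, although
$\IA_n$ itself is orderable.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{right-orderable} if it carries a total order invariant under
multiplication on the right, and \emph{orderable} if it carries one invariant
on both sides. A countable group is right-orderable exactly when it acts
faithfully on $\R$ by increasing homeomorphisms \cite{DNR}. We shall use one
classical fact about two-sided orders. A nontrivial finitely generated
ordered group has a largest proper convex subgroup; this subgroup is normal,
and the quotient is order-isomorphic to a subgroup of $\R$ \cite{MR}.

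Let $M$ be an open interval or the circle. Unless we say otherwise, groups
act on $M$ on the left and by orientation-preserving homeomorphisms. A
\emph{fixed point} of a group $V$ is a point fixed by all its elements. By a
\emph{component} of $V$ we mean a connected component of the complement of
the set of fixed points. Each component is $V$-invariant. It is an open
interval, unless $M$ is the circle and $V$ has no fixed point.

\begin{Lem}\label{Lnest}
Let $U$ and $V$ be subgroups of a group acting on $M$, and suppose that $U$
normalizes $V$. If $I$ is a component of $V$, then either $U$ preserves $I$,
or $I$ is properly contained in a component of $U$.
\end{Lem}

\begin{proof}
The group $U$ permutes the components of $V$. If $uI\ne I$ for some $u\in U$,
then $uI$ is disjoint from $I$, so $u$ fixes no point of $I$. Hence $I$ lies
in a component of $U$, and this component also contains $uI$.
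\end{proof}

Witte \cite{Witte} proved that for $n\ge3$ a subgroup of finite index in
$\SL_n(\Z)$ has no nontrivial action on the line and no faithful action on
the circle. Deroin and Hurtado \cite{DH} extended the result on the line to
irreducible lattices in semisimple Lie groups of higher rank and finite
center. See \cite[\S 1]{NavasICM} for the background to these questions.

Our subject is the corresponding problem for the automorphism group
$\Aut(F_n)$ and the outer automorphism group $\Out(F_n)$ of a free group:
\emph{is some subgroup of finite index right-orderable, or does one act
faithfully on the circle?} This belongs to the program, described in
\cite{BV06}, of deciding which rigidity properties of $\SL_n(\Z)$ these
groups share. Bridson and Vogtmann \cite{BV03} showed that for $n\ge3$ every
action of $\Aut(F_n)$ itself on the circle has finite image. Their proof
depends on torsion, and so does not pass to subgroups of finite index. For
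such subgroups, Baik, Kim and Koberda \cite{BKK} ruled out faithful actions on
compact one-manifolds by $C^1$ diffeomorphisms with derivative of bounded
variation. For $n\ge6$ these groups have property (T) \cite{KKN}, so by Navas
\cite{Navas02} their $C^{1+\alpha}$ actions on the circle with $\alpha>1/2$
have finite image. As far as we know, the problem for homeomorphisms has been
open for every $n\ge3$.

The available algebraic arguments do not apply. Property (T) shows that the
subgroups in question are not locally indicable, but a right-orderable group
need not be locally indicable \cite{Bergman}. Witte's theorem concerns a
quotient, and right-orderability is not inherited by quotients. His proof
uses Heisenberg subgroups, whereas the solvable subgroups of $\Out(F_n)$ are
virtually abelian \cite{BFH}.

We show that the answer is negative for all $n\ge6$. Our argument resembles an
idea of Linnell, Rhemtulla and Rolfsen \cite{LRR}. They observe that
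conjugation by the least positive element of a right order must preserve the
order \cite[Lemma 3.2]{LRR}. They then prove that certain groups have no such
element, by showing that the relations of the group defeat every candidate
\cite[Example 4.3]{LRR}. We work at the opposite end of the order. From
a finite family of subgroups we choose one with a maximal component. By
Lemma~\ref{Lnest}, any member of the family which normalizes this subgroup
preserves the component, and so its conjugation action respects the order
there. We then show that no member can be maximal. The use of a finite family
in which each member is dominated by another goes back to \cite{Witte}.

Section~\ref{Scomm} collects some facts of a standard kind about commuting
groups acting on an interval. Section~\ref{Strans} introduces the subgroups we
need and proves a vanishing lemma for their homomorphisms to $\R$. That lemma
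studies transvections on the homology of a finite cover of a graph, in the
spirit of Farb and Hensel \cite{FH}. In Section~\ref{Sline} we prove that no
subgroup of finite index in $\Aut(F_n)$ or $\Out(F_n)$ is right-orderable when
$n\ge6$, and in Section~\ref{Scircle} that none acts faithfully on the circle.
The last section treats congruence subgroups and small ranks. Our method does
not decide the cases $n=3,4,5$.

\section{Commuting Actions}\label{Scomm}

Throughout this section $I$ is an open interval.

\begin{Def}
An action of a group $V$ on $I$ is of \emph{translation type} if there is a
nonzero homomorphism $\tau\colon V\to\R$ such that $\tau(v)>0$ exactly when
$v$ moves every point of $I$ to the right.
\end{Def}

In this situation $\tau(v)=0$ exactly when $v$ fixes some point of $I$. The
signs of $\tau$ determine it up to a positive scalar, because for $\tau(u)>0$
the ratio $\tau(v)/\tau(u)$ can be read from the signs of the numbers
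$\tau(v^qu^{-p})$.

\begin{Lem}\label{Lcrit}
Let $V$ be a finitely generated group acting on $I$ with no fixed point.
Suppose that for some $y\in I$ the set $\{v\in V\mid vy>y\}$ is invariant
under conjugation. Then the action is of translation type.
\end{Lem}

\begin{proof}
The hypothesis implies that the stabilizer $S$ of $y$ is normal, and that
$V/S$ is an ordered group when we put $uS<vS$ for $uy<vy$. Factoring out the
largest proper convex subgroup gives a nonzero homomorphism
$\tau\colon V\to\R$ such that $\tau(u)<\tau(v)$ implies $uy<vy$.

The orbit $Vy$ accumulates at both ends of $I$, since $V$ has no fixed point.
If $\tau(v)>0$, it follows that $v^ky$ tends to the right end as
$k\to\infty$ and to the left end as $k\to-\infty$. Thus $v$ moves every point
to the right. Similarly, if $\tau(v)<0$ then $v$ moves every point to the
left. If $\tau(v)=0$, choose $u$ with $\tau(u)>0$. Then $v^ky<uy$ for all
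$k\in\Z$, and the supremum of these points is fixed by $v$.
\end{proof}

If two homomorphisms $\psi,\psi'$ on a group $W$ have images which commute
elementwise, we write $\psi\psi'$ for the homomorphism
$w\mapsto\psi(w)\psi'(w)$.

\begin{Lem}\label{Ldiag}
Let $\psi,\psi'$ be commuting actions on $I$ of a finitely generated group
$W$. Suppose that $\psi$ has no fixed point and is not of translation type.
Then $\psi\psi'$ has no fixed point.
\end{Lem}

\begin{proof}
Suppose that $\psi\psi'$ fixes $y$, so that $\psi(w)y=\psi'(w)^{-1}y$ for all
$w\in W$. If $\psi(u)y>y$, then
\[
\psi(w^{-1}uw)y=\psi(w)^{-1}\psi'(w)^{-1}\psi(u)y
>\psi(w)^{-1}\psi'(w)^{-1}y=y .
\]
By Lemma~\ref{Lcrit}, $\psi$ is of translation type, contrary to hypothesis.
\end{proof}

\begin{Lem}\label{Ltwo}
Let $V$ and $V'$ be finitely generated groups with commuting actions on $I$,
neither of which has a fixed point. Then at least one of the actions is of
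translation type.
\end{Lem}

\begin{proof}
Since $V$ is finitely generated and has no fixed point, some compact
subinterval meets every orbit. By Zorn's lemma there is a minimal nonempty
closed $V$-invariant subset $\Lambda$ of $I$, and it accumulates at both ends.
If $\Lambda$ is discrete, it is order-isomorphic to $\Z$, and
Lemma~\ref{Lcrit} applies to $V$ and any $y\in\Lambda$.

Otherwise $\Lambda$ is perfect, by minimality. We claim that every nonempty
closed $V$-invariant set $Z$ contains $\Lambda$. It suffices to see that $Z$
meets $\Lambda$. Suppose $z\in Z$ lies in a complementary interval $(p,q)$ of
$\Lambda$. There are $v_i\in V$ such that $v_ip<p$ and $v_ip\to p$. Then
$v_ip<v_iz<v_iq\le p$, so $p\in Z$. This proves the claim.

The set of points fixed by an element of $V'$ is closed and $V$-invariant, so
it is empty or contains $\Lambda$. Hence for $y\in\Lambda$ and $v'\in V'$ we
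have $v'y>y$ exactly when $v'$ moves every point to the right. Now
Lemma~\ref{Lcrit} applies to $V'$.
\end{proof}

\section{Transvections}\label{Strans}

From now on $F=F_n$ is free on a set $X$ of $n\ge6$ \emph{letters}, and
$X^{\pm}=X\cup X^{-1}$. Automorphisms are composed as functions. For
$x\in X^\pm$, let $F_x$ be the subgroup generated by the letters other than
$x^{\pm1}$. For $w\in F_x$, the \emph{transvection} $R_x(w)$ is the
automorphism which sends $x$ to $xw$ and fixes $F_x$ pointwise. It is a
\emph{Nielsen transvection} if $w\in X^\pm$. The map
$R_x\colon F_x\to\Aut(F)$ is a homomorphism. If $w\ne1$ then $R_x(w)$ is not
inner, since it is nontrivial and fixes two letters.

\begin{Lem}\label{Lrel}
Let $x\in X^\pm$, let $e$ be a letter other than $x^{\pm1}$, and let $B$ be
generated by some letters other than $x^{\pm1}$ and $e$. Put $t=R_x(e)$.
\begin{enumerate}
\item The groups $R_x(B)$, $R_e(B)$ and $R_{e^{-1}}(B)$ commute pairwise.
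\item $t^{-1}R_e(w)t=R_x(w)R_e(w)$ for all $w\in B$.
\item $t$ commutes with $R_x(w)R_e(w)R_{e^{-1}}(w)$ for all $w\in B$.
\item Suppose $h\in\Aut(F)$ preserves $B$ and fixes the letters outside $B$.
Then $h$ commutes with $t$, and $hR_y(w)h^{-1}=R_y(h(w))$ for $y\in\{x,e\}$
and $w\in B$.
\end{enumerate}
\end{Lem}

\begin{proof}
All four statements are checked on the letters. In (2), both sides send
$x\mapsto xw$ and $e\mapsto ew$. In (3), the product taken in either order
sends $x\mapsto xew$ and $e\mapsto w^{-1}ew$.
\end{proof}

Fix a normal subgroup $N$ of finite index in $F$, and write $A_0=A\cap N$ for
each subgroup $A$ of $F$. A \emph{pair} is a subgroup generated by two
distinct letters, and two pairs are \emph{disjoint} if they have no letter in
common. For disjoint pairs $P$ and $C=\langle c,d\rangle$, define
\[
W(P,C)=\langle\, C_0,\ gP_0g^{-1}\mid g\in C\,\rangle,
\qquad
T(P,C)=R_c(P_0)\cup R_d(P_0).
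\]
Note that $W(P,C)\le N$. This group is finitely generated, because $P_0$ and
$C_0$ are, and $g$ need only run through coset representatives for $C_0$ in
$C$. The definition is not symmetric in $P$ and $C$, and we shall need both
$W(P,C)$ and $W(C,P)$.

\begin{Lem}\label{Lvanish}
Let $W=W(P,C)$. Each $h\in T(P,C)$ maps $W$ onto itself. If
$\tau\colon W\to\R$ is a homomorphism such that $\tau\circ h$ is a scalar
multiple of $\tau$ for every $h\in T(P,C)$, then $\tau(gwg^{-1})=0$ for all
$g\in C$ and $w\in P_0$.
\end{Lem}

\begin{proof}
Let $h=R_y(w)$ with $y\in\{c,d\}$ and $w\in P_0$, and write $g\in C$ as a word
in $c$ and $d$. Then
\begin{equation}\label{Eslide}
h(g)=\Bigl(\prod_i g_iw^{\varepsilon_i}g_i^{-1}\Bigr)\,g,
\end{equation}
with one factor for each occurrence $y^{\varepsilon_i}$ of $y^{\pm1}$ in the
word. Here $g_i$ is the initial segment ending just after that occurrence if
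$\varepsilon_i=1$, and just before it if $\varepsilon_i=-1$. Thus
$h(g)\in Wg$. It follows that $h(C_0)\le W$, and that for $w'\in P_0$ the
element $h(gw'g^{-1})=h(g)w'h(g)^{-1}$ is conjugate in $W$ to $gw'g^{-1}$. So
$h(W)\le W$. Equality holds because $T(P,C)$ is closed under inverses.

Suppose now that $\tau(g_0wg_0^{-1})\ne0$ for some $g_0\in C$ and $w\in P_0$.
We have just seen that each $\tau\circ h$ agrees with $\tau$ on this element.
Hence $\tau\circ h=\tau$ for all $h\in T(P,C)$.

Let $Q$ be the finite group $C/C_0$. Since $C_0\le W$, the formula
$\eta(gC_0)=\tau(gwg^{-1})$ defines a function $\eta\colon Q\to\R$. Consider
the Cayley graph of $Q$, with edges $q\to qc$ and $q\to qd$. For
$y\in\{c,d\}$, give each edge $q\to qy$ the weight $\eta(qy)$, and give the
edges with the other label the weight $0$. An edge traversed backwards counts
negatively. A closed path at the identity spells an element $g\in C_0$, and by
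\eqref{Eslide} its total weight is $\tau(R_y(w)(g))-\tau(g)=0$. So the weights
are the increments of a function $f_y\colon Q\to\R$. In particular
\[
f_c(qc)-f_c(q)=\eta(qc),\qquad f_c(qd)=f_c(q),\qquad
f_d(qd)-f_d(q)=\eta(qd).
\]
We compute $\sigma=\sum_{q\in Q}f_c(q)\eta(q)$ in two ways. Replacing $q$ by
$qd$ gives
\[
\sigma=\sum_q f_c(qd)f_d(qd)-\sum_q f_c(q)f_d(q)=0.
\]
Replacing $q$ by $qc$ gives
\[
\sigma=\sum_q f_c(qc)\bigl(f_c(qc)-f_c(q)\bigr)
=\frac12\sum_q\bigl(f_c(qc)-f_c(q)\bigr)^2=\frac12\sum_q\eta(q)^2 .
\]
Therefore $\eta=0$, which contradicts the choice of $w$.
\end{proof}

\section{Actions on the Line}\label{Sline}

\begin{Thm}\label{Tline}
Let $n\ge6$, and let $\Gamma$ be a subgroup of finite index in $\Aut(F_n)$
acting on $\R$. Let $x\in X^\pm$ and let $w$ belong to a pair contained in
$F_x$. If $R_x(w)\in\Gamma$, then $R_x(w)$ acts trivially.
\end{Thm}

\begin{Cor}\label{Cro}
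For $n\ge6$, no subgroup of finite index in $\Aut(F_n)$ or $\Out(F_n)$ is
right-orderable.
\end{Cor}

\begin{proof}
A right-orderable subgroup would act faithfully on $\R$. In the case of
$\Out(F_n)$, pull this action back to the preimage in $\Aut(F_n)$. By
Theorem~\ref{Tline}, a nontrivial power of a Nielsen transvection acts
trivially. Such a power is not inner, so we have a contradiction.
\end{proof}

We prove the theorem in a form which will also serve for the circle. Let
$\Gamma$ be a normal subgroup of finite index in $\Aut(F)$. Call a normal
subgroup $N$ of finite index in $F$ \emph{adapted} to $\Gamma$ if
$R_x(N\cap F_x)\le\Gamma$ for all $x\in X^\pm$. Such an $N$ exists: pull back
each $R_x^{-1}(\Gamma)$ by the retraction $F\to F_x$, and intersect over $x$.
Given $N$, let $\cF$ be the finite family of all the subgroups
\[
R_x(W(P,C))\le\Gamma,
\]
where $x\in X^\pm$ and $P,C$ are disjoint pairs in $F_x$. For any $x\in X^\pm$
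and any pair $P\le F_x$, the group $R_x(P_0)$ lies in a member of $\cF$.

\begin{Prop}\label{Pmain}
Let $\Gamma$, $N$ and $\cF$ be as above, and let $\Gamma$ act on $M$, which is
the line or the circle. If $M$ is the circle, assume that every
$\Aut(F)$-conjugate of a member of $\cF$ has a fixed point. Then every member
of $\cF$ acts trivially.
\end{Prop}

\begin{proof}
Suppose that some point is moved by a member of $\cF$. Only finitely many
components of members of $\cF$ contain this point. Let $J$ be one which is
maximal under inclusion. Then no component of a member of $\cF$ properly
contains $J$. Lemma~\ref{Lnest} therefore gives the following.
\begin{itemize}
\item[$(*)$] Let $I\supseteq J$ be a component of a subgroup $V\le\Gamma$. If
$U$ normalizes $V$ and lies in a member of $\cF$, then $U$ preserves $I$.
\end{itemize}

Say $J$ is a component of $R_x(W(P,C))$. Put
\[
B=\langle P,C\rangle,\qquad W_1=W(P,C),\qquad W_2=W(C,P),
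\]
so that $W_1,W_2\le B_0$. As $n\ge6$, there is a letter $e$ which is outside
$B$ and different from $x^{\pm1}$. Let $t=R_x(e)$. For $j\ge0$ define
homomorphisms on $B_0$ by
\[
\theta_j(w)=t^{-j}R_x(w)t^j,\qquad \phi_j(w)=t^{-j}R_e(w)t^j .
\]
The element $t$ need not belong to $\Gamma$, but these homomorphisms take
their values in $\Gamma$ because $\Gamma$ is normal. By Lemma~\ref{Lrel}, the
images of $\theta_j$ and $\phi_j$ commute, and
\begin{equation}\label{Echain}
\phi_{j+1}=\theta_j\phi_j .
\end{equation}
Let $\psi$ be any of the $\theta_j$ or $\phi_j$. Each
$h\in T(P,C)\cup T(C,P)$ preserves $B$ and acts trivially on $F/N$, so it
preserves $B_0$. By Lemma~\ref{Lrel}(4),
\begin{equation}\label{Eequiv}
h\psi(w)h^{-1}=\psi(h(w))\qquad(w\in B_0).
\end{equation}
The groups $\psi(W_1)$ and $\psi(W_2)$ are $\Aut(F)$-conjugates of members of
$\cF$, so their components are intervals. We call such a component
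\emph{wild} if the action of the group on it is not of translation type.

\smallskip
\emph{Step 1. If $I\supseteq J$ is a component of $\psi(W_1)$ or $\psi(W_2)$,
then $I$ is contained in a wild component of $\psi(W_1)$ or $\psi(W_2)$.}

By symmetry we may take $I$ to be a component of $\psi(W_1)$. Assume it is not
wild, and let $\tau\colon W_1\to\R$ be the associated nonzero homomorphism.
Each $h\in T(P,C)$ lies in a member of $\cF$, and it normalizes $\psi(W_1)$ by
\eqref{Eequiv} and Lemma~\ref{Lvanish}. So $h$ preserves $I$, by $(*)$. Now
\eqref{Eequiv} shows that $\tau\circ h$ has the same signs as $\tau$, and is
therefore a multiple of $\tau$. By Lemma~\ref{Lvanish}, $\tau$ vanishes on all
the $C$-conjugates of $P_0$. It is then nonzero on $C_0$. Thus every element
of $\psi(P_0)$ fixes a point of $I$, while some element of $\psi(C_0)$ fixes
none.

Since $C_0\le W_2$, the interval $I$ lies in a component $I'$ of $\psi(W_2)$.
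If $I'$ were not wild, the same argument with $P$ and $C$ exchanged would give
an element of $\psi(P_0)$ fixing no point of $I'$. This is impossible, as
$I\subseteq I'$. Hence $I'$ is wild.

\smallskip
Let us say that $\psi$ \emph{covers} $J$ if at least one of $\psi(W_1)$ and
$\psi(W_2)$ has no fixed point in $J$.

\smallskip
\emph{Step 2. If $\theta_j$ or $\phi_j$ covers $J$, then so does
$\phi_{j+1}$.}

Among the components of the four groups $\theta_j(W_i)$ and $\phi_j(W_i)$
which contain $J$, choose a maximal one $I$. By Step 1 and maximality, $I$ is
a wild component of $\psi(W_k)$ for some $\psi\in\{\theta_j,\phi_j\}$ and some
$k$. Let $\psi'$ be the other one of $\theta_j,\phi_j$. The group $\psi'(W_k)$
commutes with $\psi(W_k)$, so it preserves $I$ by Lemma~\ref{Lnest} and the
choice of $I$. By Lemma~\ref{Ldiag} and \eqref{Echain}, $\phi_{j+1}(W_k)$ has
no fixed point in $I$, and hence none in $J$.

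\smallskip
\emph{Step 3. Choose $m\ge1$ with $e^m\in N$. Then $t^m\in\Gamma$ and
$t^mJ=J$.}

The groups $\theta_0(W_1)$ and $\theta_0(W_2)$ are members of $\cF$. By Step 1
and the maximality of $J$, the interval $J$ is a wild component of
$\theta_0(W_k)$ for some $k$. The groups $R_e(W_k)$ and $R_{e^{-1}}(W_k)$ are
members of $\cF$ which commute with $\theta_0(W_k)$, so they preserve $J$ by
$(*)$. Put
\[
\delta(w)=R_x(w)R_e(w)R_{e^{-1}}(w)\qquad(w\in W_k).
\]
The group $\delta(W_k)$ preserves $J$, and by Lemma~\ref{Ldiag} it has no
fixed point there. So $J$ is a component of $\delta(W_k)$. The element
$t^m=R_x(e^m)$ lies in a member of $\cF$, and it commutes with $\delta(W_k)$
by Lemma~\ref{Lrel}(3). Another application of $(*)$ gives $t^mJ=J$.

\smallskip
We can now finish the proof. Since $\theta_0$ covers $J$, Step 2 shows that
$\phi_1,\dots,\phi_m$ all cover $J$. But $\phi_m$ is the conjugate of $\phi_0$
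by $t^m$, which belongs to $\Gamma$ and preserves $J$. Hence $\phi_0$ covers
$J$. The groups $\phi_0(W_1)$ and $\phi_0(W_2)$ are members of $\cF$, so by
Step 1 and the maximality of $J$, the interval $J$ is a wild component of
$\phi_0(W_l)$ for some $l$. It is also a wild component of $\theta_0(W_k)$.
These two groups are finitely generated and commute, which contradicts
Lemma~\ref{Ltwo}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tline}]
Apply Proposition~\ref{Pmain} to the normal core of $\Gamma$ and any $N$
adapted to it. Choose $m\ge1$ with $w^m\in N$. Then $R_x(w)^m$ lies in a
member of $\cF$, so it acts trivially. An increasing homeomorphism of finite
order is the identity, and the result follows.
\end{proof}

\section{Actions on the Circle}\label{Scircle}

\begin{Thm}\label{Tcircle}
Let $n\ge6$, and let $\Gamma$ be a subgroup of finite index in $\Aut(F_n)$
acting on the circle by homeomorphisms, not necessarily preserving
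orientation. Let $x\in X^\pm$ and let $w$ belong to a pair contained in $F_x$.
Then some positive power of $R_x(w)$ lies in $\Gamma$ and acts trivially.
Consequently no subgroup of finite index in $\Aut(F_n)$ or $\Out(F_n)$ acts
faithfully on the circle.
\end{Thm}

We have to arrange the fixed points required in Proposition~\ref{Pmain}. Here
\emph{measure} means Borel probability measure. We use the following standard
facts about orientation-preserving actions on the circle, for which see
\cite{Ghys}.
\begin{itemize}
\item A group with no finite orbit has a unique minimal closed invariant set.
Collapsing the closures of its complementary intervals gives a circle on
which the action is minimal.
\item A group acting freely is semiconjugate to an isomorphic group of
rotations. If it is infinite, it therefore has exactly one invariant measure.
\item The rotation number $\rot$, with values in $\R/\Z$, is invariant under
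conjugation. On a group preserving a measure it is a homomorphism, and its
kernel fixes the support of the measure pointwise.
\end{itemize}

\begin{Lem}\label{Lmeasure}
Let $\psi,\psi'$ be commuting actions of a group $W$ on the circle. If $\psi$
has no invariant measure, then $\psi'$ has one and $\psi\psi'$ has none.
\end{Lem}

\begin{proof}
The action $\psi$ has no finite orbit. Its minimal set is preserved by
$\psi'$, so both actions descend to the collapsed circle $S$. There is no
$\psi$-invariant measure on $S$: it would have no atoms, and would lift to the
original circle.

Let $Z$ be the group of homeomorphisms of $S$ induced by $\psi'(W)$. The fixed
set of an element of $Z$ is closed and $\psi$-invariant, so $Z$ acts freely by
minimality. If $Z$ were infinite, its unique invariant measure would be
$\psi$-invariant. So $Z$ is finite. The preimage of a $Z$-orbit is a finite
union of points and closed intervals. Its boundary is a finite
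$\psi'$-invariant set, which carries an invariant measure.

Let $W'$ be the kernel of $W\to Z$. A $\psi\psi'$-invariant measure would
project to a $\psi(W')$-invariant measure on $S$. Averaging over $W/W'$ would
then give a $\psi$-invariant measure on $S$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tcircle}]
After passing to a subgroup of finite index, we may assume that $\Gamma$ is
normal in $\Aut(F)$ and preserves orientation. Choose $N$ adapted to $\Gamma$.
Let $x\in X^\pm$, let $P,C$ be disjoint pairs in $F_x$, and put
$B=\langle P,C\rangle$.

We claim that $R_x(B_0)$ preserves a measure. Define $e$, $t$, $\theta_j$,
$\phi_j$ and $m$ as in the proof of Proposition~\ref{Pmain}, and suppose that
$\theta_0$ has no invariant measure. By \eqref{Echain} and
Lemma~\ref{Lmeasure}, none of $\phi_1,\dots,\phi_m$ has an invariant measure.
Neither does $\phi_0$, since it is conjugate to $\phi_m$ by $t^m\in\Gamma$. As
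$\phi_0$ commutes with $\theta_0$, this contradicts Lemma~\ref{Lmeasure}, and
the claim is proved.

It follows that $\rho(u)=\rot(R_x(u))$ defines a homomorphism
$B_0\to\R/\Z$. By \eqref{Eequiv}, $\rho\circ h=\rho$ for $h\in T(P,C)$. Let
$A$ be the quotient of the abelianization of $W(P,C)$ by the relations
$h(u)=u$, for $h\in T(P,C)$ and $u\in W(P,C)$. Then $A$ is a finitely
generated abelian group, and the restriction of $\rho$ to $W(P,C)$ factors
through it. By Lemma~\ref{Lvanish}, every homomorphism $A\to\R$ kills the
images of the groups $gP_0g^{-1}$ with $g\in C$. These images therefore lie in
the finite torsion subgroup of $A$. So for each $g\in C$,
\begin{equation}\label{Eker}
\{w\in P_0\mid \rho(gwg^{-1})=0\}
\end{equation}
is a subgroup of finite index in $P$. It depends only on the coset $gC_0$.

Apply all this to every choice of $x$, $P$ and $C$, and to each of the actions
of $\Gamma$ obtained by composing the given one with conjugation by an element
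of $\Aut(F)$. Up to conjugacy of actions there are finitely many of these,
since $\Gamma$ has finite index. So only finitely many subgroups \eqref{Eker}
arise. Each pair is a retract of $F$. Hence there is a normal subgroup
$N'\le N$ of finite index in $F$ such that, for every pair $P$, the group
$N'\cap P$ is contained in all the subgroups \eqref{Eker} belonging to $P$.

Form the groups $W'(P,C)$ and the family $\cF'$ using $N'$ in place of $N$.
In each of the actions just considered, $\rho$ vanishes on
$g(N'\cap P)g^{-1}$ for $g\in C$. It also vanishes on $N'\cap C$, as we see by
exchanging $P$ and $C$. So $\rho$ vanishes on $W'(P,C)$, and $R_x(W'(P,C))$
fixes the support of a measure pointwise. In terms of the original action,
every $\Aut(F)$-conjugate of a member of $\cF'$ has a fixed point.

By Proposition~\ref{Pmain}, the members of $\cF'$ act trivially. This proves
the first assertion, since a positive power of $w$ lies in $N'$. The second
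follows as in Corollary~\ref{Cro}.
\end{proof}

\section{Examples}

Let $\IA_n$ be the kernel of the map $\Aut(F_n)\to\GL_n(\Z)$. This group is
residually torsion-free nilpotent \cite{BL}, and hence orderable. For the
subgroups of finite index which contain it, Corollary~\ref{Cro} can be
strengthened.

\begin{Prop}\label{Pcong}
Let $n\ge6$, and let $\Gamma$ be a subgroup of finite index in $\Aut(F_n)$
containing $\IA_n$. Then $\Gamma$ has no nontrivial right-orderable quotient.
\end{Prop}

\begin{proof}
We show that every action of $\Gamma$ on $\R$ is trivial. By a theorem of
Magnus \cite{Magnus}, $\IA_n$ is generated by the automorphisms $R_x([a,b])$
and $R_x(a)R_{x^{-1}}(a)$, where $x,a,b$ are distinct letters. Those of the
first kind act trivially by Theorem~\ref{Tline}. For one of the second kind,
choose $m\ge1$ so that $R_x(a^m)$ and $R_{x^{-1}}(a^m)$ lie in $\Gamma$. Their
product is the $m$th power of the generator, and it acts trivially by
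Theorem~\ref{Tline}. Hence the generator acts trivially too.

The action thus factors through a subgroup of finite index in $\GL_n(\Z)$. Its
intersection with $\SL_n(\Z)$ acts trivially by Witte's theorem \cite{Witte}.
So the image of $\Gamma$ is a finite group of increasing homeomorphisms, and
is trivial.
\end{proof}

\begin{Ex}
For $q\ge3$, let $\Gamma(q)$ be the kernel of $\Aut(F_n)\to\GL_n(\Z/q\Z)$.
This is an extension of $\IA_n$ by a torsion-free congruence subgroup, so it
is torsion-free and the argument of \cite{BV03} does not apply to it. If
$n\ge6$, then $\Gamma(q)$ has no nontrivial action on the line by
Proposition~\ref{Pcong}, and no faithful action on the circle by
Theorem~\ref{Tcircle}.
\end{Ex}

Some restriction on the rank is necessary.

\begin{Ex}
The group $\Out(F_2)\cong\GL_2(\Z)$ has a free subgroup of finite index. Its
preimage in $\Aut(F_2)$ is an extension of $F_2$ by a free group, and so is
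right-orderable. Thus Corollary~\ref{Cro} fails for $n=2$. The group
$\Aut(F_3)$ has a subgroup of finite index which maps onto a nonabelian free
group \cite{GL}, and this subgroup has many nontrivial actions on the line. We
do not know whether any subgroup of finite index in $\Aut(F_3)$ has a faithful
one.
\end{Ex}

The proof of Proposition~\ref{Pmain} uses six letters: two for each of $P$ and
$C$, together with $x$ and $e$. This is why the ranks $3$, $4$ and $5$ remain
open. For $n\ge6$, we also do not know whether the conclusion of
Proposition~\ref{Pcong} holds for subgroups of finite index which do not
contain $\IA_n$.

\end{document}
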